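\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\mc}{\mathcal}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Infinite braid groups and the Tits alternative]{Infinite braid groups and the Tits alternative for derived categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth complex projective variety whose group of derived autoequivalences contains the braid group on infinitely many strands. It follows that groups of derived autoequivalences need not satisfy the Tits alternative.
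\end{abstract}

\maketitle

\section{Statements of results}

All varieties are over $\CC$. If $X$ is a smooth variety then $D(X)$ denotes its bounded derived category of coherent sheaves, and $\Aut D(X)$ the group of isomorphism classes of exact $\CC$-linear autoequivalences of $D(X)$.

A group \emph{satisfies the Tits alternative} if each of its subgroups is either virtually solvable or contains a free group of rank two. Tits \cite{Tits} proved this for linear groups in characteristic $0$. It holds for automorphism groups of smooth projective varieties by Campana, Wang and Zhang \cite{CWZ}, and for mapping class groups of compact surfaces by Ivanov \cite{Ivanov} and McCarthy \cite{McCarthy}.

For $X$ smooth and projective, the group $\Aut D(X)$ is related to all three classes. It acts linearly on cohomology, it contains $\Aut(X)$, and mirror symmetry makes it an analogue of a mapping class group (see \cite{DHKK, Smith}). Moreover, by a theorem of Rouquier \cite{Rouquier} its identity component is the algebraic group
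$$
\Aut^0D(X):=\Pic^0(X)\rtimes \Aut^0(X).
$$
One is thus led to ask whether $\Aut D(X)$ always satisfies the Tits alternative. We show that it does not.

\begin{thm}\label{T:tits} There exists a smooth projective variety $X$ with the following properties.

(1) The group $\Aut D(X)$ has a subgroup which is locally solvable but not virtually solvable. In particular, $\Aut D(X)$ does not satisfy the Tits alternative.

(2) The group $\Aut D(X)$ is not residually finite, and is not linear over any field.

(3) Statements (1) and (2) also hold for $\Aut D(X)/\Aut^0D(X)$, and for the kernel of the action of $\Aut D(X)$ on $K_0(X)$.
\end{thm}

Let $B_\infty=\bigcup_nB_n$ be the braid group on infinitely many strands. It has generators $\sigma_1,\sigma_2,\dots$ and relations
$$
\sigma_n\sigma_{n+1}\sigma_n=\sigma_{n+1}\sigma_n\sigma_{n+1},\qquad \sigma_m\sigma_n=\sigma_n\sigma_m\quad (|m-n|\geq 2).
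$$
We deduce \ref{T:tits} from the following more precise result.

\begin{thm}\label{T:braid} There exist a smooth projective variety $X$ and an injective homomorphism
$$
B_\infty\hookrightarrow \Aut D(X)
$$
whose image acts trivially on $K_0(X)$ and has trivial intersection with $\Aut^0D(X)$.
\end{thm}

\begin{rem} The closest earlier result we know is that of Seidel and Thomas \cite{ST}: in dimension at least two, an $A_n$-configuration of spherical objects defines a faithful action of $B_{n+1}$. The Euler form has rank at least $n-1$ on such a configuration, so on a given variety $n$ is bounded. To get around this bound we replace spherical objects by copies of a \emph{phantom}, that is, a nonzero admissible subcategory with vanishing Grothendieck group. Phantoms were discovered in \cite{BBKS, GO}, and we use the one found by Krah \cite{Krah}.
\end{rem}

The configuration which takes the place of a chain of spherical objects is the following. For an admissible subcategory $\mc A$ we write $\pi_{\mc A}$ for the right adjoint of its inclusion.

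\begin{thm}\label{T:chain} There exist a smooth projective variety $Z$ and phantoms $\mc A_n\subset D(Z)$ ($n\in\ZZ$) such that the following hold for $m\neq n$.

(1) If $m$ is even and $|m-n|=1$ then $\pi_{\mc A_m}$ restricts to an equivalence $\mc A_n\rightarrow\mc A_m$.

(2) In all other cases $\Hom(\mc A_m,\mc A_n)=0$.
\end{thm}

In particular, the admissible subcategories of $D(Z)$ do not satisfy the ascending chain condition. We use \ref{T:chain} only as a tool. The variety $X$ in \ref{T:tits} and \ref{T:braid} is the projective completion of the canonical bundle of $Z$.

\begin{rem} The subgroup in \ref{T:tits} (1) is not finitely generated. The results of Tits, Campana--Wang--Zhang, Ivanov and McCarthy quoted above concern all subgroups, and it is the analogue of these results that fails. We do not know whether every finitely generated subgroup of $\Aut D(X)$ is virtually solvable or contains a free group of rank two.
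\end{rem}

The main construction is in section \ref{S:kernel}. There we combine translations on an abelian fibration with a theorem of Thomason to produce a functor whose matrix coefficients, with respect to an infinite sequence of subcategories, form the identity matrix.

\section{Kernels, phantoms, and twists}

In this section we fix notation and state the known results that we use.

\begin{pg} All functors are derived, and $\Hom^*(E,F):=\bigoplus_n\Hom(E,F[n])$. We identify a Fourier--Mukai functor between smooth projective varieties with its kernel. Morphisms, isomorphisms and cones of such functors are always taken in the derived category of the product. Compositions and adjoints of Fourier--Mukai functors are again Fourier--Mukai functors, and the adjunctions hold at the level of kernels \cite{CW}. We denote the right adjoint of $F$ by $F^R$.

The notation $\mc C=\langle\mc A,\mc B\rangle$ means that $\mc A$ and $\mc B$ generate $\mc C$ and $\Hom(\mc B,\mc A)=0$. On a smooth projective variety the components of a semiorthogonal decomposition of an admissible subcategory are admissible, and a finite semiorthogonal sequence of admissible subcategories generates an admissible subcategory.
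\end{pg}

\begin{thm}[Orlov]\label{T:orlov} Let $M$ be a smooth projective variety and let $\Theta\colon D(M)\rightarrow D(M)$ be a Fourier--Mukai functor. Then there exist a smooth projective variety $V$ and fully faithful Fourier--Mukai functors $\alpha_1,\alpha_2\colon D(M)\rightarrow D(V)$ such that
$$
\alpha_2^R\alpha_1=0,\qquad \alpha_1^R\alpha_2\simeq\Theta .
$$
\end{thm}

This is \cite[Theorem 4.15]{Orlov}, applied to the gluing of two copies of the dg category of perfect complexes on $M$ along the bimodule defined by $\Theta$. The translation from dg functors and bimodules to kernels is \cite[Theorem 8.9]{Toen}.

\begin{thm}[{Thomason \cite[\S 2]{Thomason}}]\label{T:thomason} Let $\mc D$ be an essentially small triangulated category, and let $\mc D'\subset\mc D$ be a strictly full triangulated subcategory such that every object of $\mc D$ is a direct summand of an object of $\mc D'$. Then an object of $\mc D$ lies in $\mc D'$ if and only if its class lies in the image of $K_0(\mc D')\rightarrow K_0(\mc D)$.
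\end{thm}

\begin{pg}\label{P:phantom} Let $S$ be the blowup of $\PP^2$ in ten very general points. By \cite{Krah} there is an exceptional collection of line bundles $L_1,\dots,L_{13}$ on $S$ whose right orthogonal $\mc P\subset D(S)$ is a phantom. The left mutation through $L_i$ is the cone of the evaluation map $L_i^\vee\boxtimes L_i\rightarrow\OO_\Delta$. Composing these mutations we get a kernel $P\in D(S\times S)$ and a morphism
$$
\OO_\Delta\rightarrow P
$$
such that the functor $P$ takes values in $\mc P$ and $A\rightarrow P(A)$ is an isomorphism for $A\in\mc P$.

Since $S$ has a full exceptional collection, we have $K_0(S\times S)=K_0(S)\otimes K_0(S)$ and the Euler pairing on $K_0(S)$ is perfect. The class of a kernel is therefore determined by its action on $K_0(S)$. The action of $P$ factors through $K_0(\mc P)=0$, so
\begin{equation}\label{E:classzero}
[P]=0\quad\text{in }K_0(S\times S).
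\end{equation}
\end{pg}

\begin{pg}\label{P:twist} Let $Z$ be a smooth projective variety, let $p\colon X\rightarrow Z$ be the $\PP^1$-bundle obtained by adding a section at infinity to the total space of $\omega_Z$, and let $z\colon Z\hookrightarrow X$ be the zero section. We identify $Z$ with its image. The right adjoint of $z_*$ is $z^!=z^*(-)\otimes\omega_Z[-1]$. The functor $z_*$ is spherical, and the cone of $\id\rightarrow z^!z_*$ is $(-)\otimes\omega_Z[-1]$, a shift of the Serre functor of $D(Z)$.

For an admissible subcategory $\mc A\subset D(Z)$ let $T_{\mc A}$ be the twist associated to $z_*|_{\mc A}$. Thus for $E\in D(X)$ there is a functorial distinguished triangle
\begin{equation}\label{E:twist}
z_*\pi_{\mc A}z^!E\rightarrow E\rightarrow T_{\mc A}E\rightarrow
\end{equation}
whose first map is the counit of adjunction.
\end{pg}

\begin{thm}\label{T:factor} The functor $T_{\mc A}$ is an autoequivalence of $D(X)$. If $\mc C=\langle\mc A,\mc B\rangle$ is an admissible subcategory of $D(Z)$ then $T_{\mc C}\simeq T_{\mc A}T_{\mc B}$.
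\end{thm}

This is a case of the factorization theorem for spherical functors \cite[Theorem 11]{AA}, \cite[\S 4]{HLS}. That theorem says that if the cotwist of a spherical functor is a shift of the Serre functor of its source, then its restriction to each component of a semiorthogonal decomposition is spherical with the same property, and its twist is the ordered product of the twists of these restrictions. One applies it first to $z_*$ and then to $z_*|_{\mc C}$.

The following consequence is a variant of the braiding criteria in \cite{ST, AL}.

\begin{lem}\label{L:relations} Let $\mc A,\mc B\subset D(Z)$ be admissible subcategories with $\Hom(\mc B,\mc A)=0$.

(1) If $\Hom(\mc A,\mc B)=0$ then $T_{\mc A}T_{\mc B}\simeq T_{\mc B}T_{\mc A}$.

(2) If $\pi_{\mc A}$ restricts to an equivalence $\mc B\rightarrow\mc A$ then $T_{\mc A}T_{\mc B}T_{\mc A}\simeq T_{\mc B}T_{\mc A}T_{\mc B}$.
\end{lem}
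\begin{proof}
Put $\mc C=\langle\mc A,\mc B\rangle$. In case (1) we also have $\mc C=\langle\mc B,\mc A\rangle$, so \ref{T:factor} applies.

For (2), write $\mc C=\langle\mc M,\mc A\rangle$, where $\mc M$ consists of the cones of the counits $\pi_{\mc A}B\rightarrow B$ for $B\in\mc B$. For $B,B'\in\mc B$ the map
$$
\Hom^*(B,B')\rightarrow\Hom^*(\pi_{\mc A}B,B')=\Hom^*(\pi_{\mc A}B,\pi_{\mc A}B')
$$
is bijective, so $\Hom(\mc M,\mc B)=0$. Since $\pi_{\mc A}|_{\mc B}$ is essentially surjective, $\mc B$ and $\mc M$ generate $\mc C$. Hence $\mc C=\langle\mc B,\mc M\rangle$, and \ref{T:factor} gives
$$
T_{\mc A}T_{\mc B}\simeq T_{\mc M}T_{\mc A}\simeq T_{\mc B}T_{\mc M}.
$$
Therefore $T_{\mc A}T_{\mc B}T_{\mc A}\simeq T_{\mc B}T_{\mc M}T_{\mc A}\simeq T_{\mc B}T_{\mc A}T_{\mc B}$.
\end{proof}

\section{A kernel with diagonal matrix coefficients}\label{S:kernel}

We keep the notation of \ref{P:phantom}. The goal of this section is the following.

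\begin{prop}\label{P:key} There exist a smooth projective variety $M$, fully faithful Fourier--Mukai functors $G_i\colon D(S)\rightarrow D(M)$ ($i\in\ZZ$), an autoequivalence $\gamma$ of $D(M)$ with $\gamma G_i\simeq G_{i+1}$, a Fourier--Mukai functor $\Psi\colon D(M)\rightarrow D(M)$, and morphisms $u,v\colon\id\rightarrow\Psi$ such that the following hold for $A,A'\in\mc P$.

(1) If $i\neq j$ then $\Hom^*(G_iA,\Psi G_jA')=0$.

(2) Composition with $u$ is a bijection
$$
\Hom^*(G_iA,G_iA')\rightarrow\Hom^*(G_iA,\Psi G_iA').
$$

(3) We have $vG_i=i\cdot uG_i$ as morphisms of kernels $G_i\rightarrow\Psi G_i$.
\end{prop}

\begin{pg}\label{P:schoen} We first produce infinitely many disjoint rigid curves on one of the threefolds studied by Schoen \cite{Schoen}.

Let $f\colon R\rightarrow\PP^1$ be the rational elliptic surface defined by a general pencil of plane cubics, and fix a zero section. The fibers are integral and at worst nodal, so the smooth locus of $f$ is a commutative group scheme over $\PP^1$ whose translation action extends to $R$ \cite[II.2.7]{DR}. Every section is a $(-1)$-curve and the group of sections has rank $8$. Choose a section $s$ of infinite order and let $D_i\subset R$ be the image of $i\cdot s$.

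Let $\Sigma\subset\PP^1(\CC)$ consist of the critical values of $f$ and the points $b$ for which $s(b)$ is torsion. This set is countable, so we can choose $\mu\in\Aut(\PP^1)$ with $\mu(\Sigma)\cap\Sigma=\emptyset$. Let
$$
\kappa\colon Y\hookrightarrow R\times R
$$
be the fiber product of $f$ and $\mu\circ f$. These two maps have no common critical value, so $Y$ is a smooth projective threefold, flat over $\PP^1$. The fiber product $J\subset Y$ of the two smooth loci is a group scheme over $\PP^1$ acting on $Y$.

The Cartier divisor $Y$ meets $D_i\times D_i\simeq\PP^1\times\PP^1$ in the graph of an isomorphism. Call this curve $C_i$. Then
\begin{equation}\label{E:restrict}
\kappa^*\OO_{D_i\times D_i}\simeq\OO_{C_i}.
\end{equation}
The curves $C_i$ are sections of $J$, and $C:=C_0$ is the zero section, with normal bundle $\OO(-1)^{\oplus2}$. They are pairwise disjoint. Indeed, if $C_i$ and $C_j$ meet over $b$ with $i\neq j$, then $(i-j)s$ vanishes at both $b$ and $\mu^{-1}(b)$, contrary to the choice of $\mu$.
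\end{pg}

\begin{lem}\label{L:nbhd} There exist an open neighborhood $U\subset J$ of $C$ and functions $\phi_1,\dots,\phi_r$ on $U$ with common zero locus $C$ such that each nonvanishing locus $U_{\phi_k}$ is affine. In particular, $U\setminus C$ is quasi-affine.
\end{lem}
\begin{proof}
Let $R\rightarrow\overline R$ be the contraction of $D_0$ to a point $o$. Choose an affine neighborhood $\overline R{}^\circ$ of $o$ avoiding the images of the critical points of $f$, and let $R^\circ\subset R$ be its preimage. The map $R^\circ\rightarrow\overline R{}^\circ\times\PP^1$ is proper and quasi-finite, hence finite, so $f|_{R^\circ}$ is affine.

Put $U=Y\cap(R^\circ\times R^\circ)$. For the $\phi_k$ take the pullbacks, along both projections, of a set of generators of the ideal of $o$. Their common zero locus is $Y\cap(D_0\times D_0)=C$. If $\phi$ is one of these generators then $R^\circ_\phi=\overline R{}^\circ_\phi$ is affine, and so is its preimage under either projection $U\rightarrow R^\circ$, since these projections are affine.
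\end{proof}

The next lemma is the only step of the construction that uses \eqref{E:classzero}. Its proof adapts the method of Thomason and Trobaugh \cite[\S 5]{TT} for extending perfect complexes. We write $S^2$ for $S\times S$.

\begin{lem}\label{L:N} There exist an object $N\in D(U\times S^2)$ supported on $C\times S^2$ and a morphism $\nu\colon\OO_C\boxtimes P\rightarrow N$ such that for every $K\in D(S^2)$ the map
$$
\Hom^*(K,P)\rightarrow\Hom^*(\OO_C\boxtimes K,N),\qquad g\mapsto\nu\circ(1\boxtimes g)
$$
is bijective.
\end{lem}
\begin{proof}
Let $\OO_U(n)$ be the pullback of $\OO_{\PP^1}(n)$. Since the normal bundle of $C$ has rank $2$ and determinant $\OO(-2)$, duality gives
$$
\Hom(\OO_C,\OO_U(n)[q])\simeq H^{q-2}(\PP^1,\OO(n-2)).
$$
Thus $\Hom^*(\OO_C,\OO_U(1))=0$, while $\Hom^*(\OO_C,\OO_U[3])$ is one-dimensional, spanned by a morphism $\tau\colon\OO_C\rightarrow\OO_U[3]$. By the K\"unneth formula the morphism
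$$
\tau\boxtimes1\colon\OO_C\boxtimes P\rightarrow N_0:=\OO_U[3]\boxtimes P
$$
has the required bijectivity property. It remains to correct the support.

Put $W=U\times S^2$ and $W^\circ=(U\setminus C)\times S^2$. Let $\mc T\subset D(W)$ be the triangulated subcategory of objects $Q$ such that $\Hom^*(\OO_C\boxtimes K,Q)=0$ for all $K\in D(S^2)$. It suffices to find $Q\in\mc T$ and a morphism $Q\rightarrow N_0$ which is an isomorphism over $W^\circ$. We can then take $N$ to be its cone and $\nu$ the composition of $\tau\boxtimes 1$ with $N_0\rightarrow N$.

Let $\Lambda_n$ be the Koszul complex on $\phi_1^n,\dots,\phi_r^n$ with its last term $\OO_W$ removed, placed in degrees $\leq0$. It is a bounded complex of free $\OO_W$-modules of finite rank, and the augmentation $\Lambda_n\rightarrow\OO_W$ is a quasi-isomorphism over $W^\circ$. The colimit of the duals $\Lambda_n^\vee$ is the \v Cech complex of the covering of $W^\circ$ by the $W_{\phi_k}$. As perfect complexes are compact, for $Q,Q'\in D(W)$ we get
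\begin{equation}\label{E:lift}
\Hom(Q|_{W^\circ},Q'|_{W^\circ})=\varinjlim_n\Hom(\Lambda_n\otimes Q,Q').
\end{equation}
Moreover $\Lambda_n\otimes Q\in\mc T$ whenever $Q\in\mc T$.

Let $\mc T^\circ\subset D(W^\circ)$ be the full subcategory of objects isomorphic to restrictions of objects of $\mc T$. By \eqref{E:lift} it is closed under cones, so it is a triangulated subcategory. If $H$ is an ample line bundle on $S^2$ then $\mc T^\circ$ contains $\OO_U(1)\boxtimes H^{\otimes m}$ for every $m\in\ZZ$. The pullback of $H$ to $W^\circ$ is ample because $U\setminus C$ is quasi-affine, so these objects generate $D(W^\circ)$ up to direct summands. Thus \ref{T:thomason} applies to $\mc T^\circ$.

By \eqref{E:classzero} the class of $N_0|_{W^\circ}$ is zero. Hence there is an isomorphism $Q_0|_{W^\circ}\simeq N_0|_{W^\circ}$ with $Q_0\in\mc T$. By \eqref{E:lift} it extends to a morphism $\Lambda_n\otimes Q_0\rightarrow N_0$ for some $n$, and we take $Q=\Lambda_n\otimes Q_0$.
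\end{proof}

\begin{pg}\label{P:conv} We now let $N$ act by convolution. Put $\Gamma=U\times_{\PP^1}Y$, with flat projections $w\colon\Gamma\rightarrow U$ and $q\colon\Gamma\rightarrow Y$, and let $a\colon\Gamma\rightarrow Y$ be the action map. For $N'\in D(U\times S^2)$ supported on $C\times S^2$ set
$$
\Phi_{N'}:=\big((q,a)\times\id_{S^2}\big)_*(w\times\id_{S^2})^*N'.
$$
Since $w^{-1}(C)\simeq Y$ is proper, this is an object of $D(Y\times Y\times S^2)$. We view it as an endofunctor of $D(Y\times S)$, with the first copies of $Y$ and $S$ as the source. The construction is functorial in $N'$, and $\Phi_{\OO_C\boxtimes\OO_\Delta}=\id$. The composition $\OO_C\boxtimes\OO_\Delta\rightarrow\OO_C\boxtimes P\rightarrow N$ therefore defines a morphism
$$
e\colon\id\rightarrow\Phi_N .
$$
\end{pg}

\begin{lem}\label{L:delta} Let $A,A'\in\mc P$. If $i\neq j$ then
$$
\Hom^*(\OO_{C_i}\boxtimes A,\Phi_N(\OO_{C_j}\boxtimes A'))=0.
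$$
If $i=j$ then $g\mapsto e\circ(1\boxtimes g)$ is a bijection from $\Hom^*(A,A')$ to this space.
\end{lem}
\begin{proof}
The map $w$ identifies $q^{-1}(C_j)$ with $U$. Under this identification $a$ becomes the open immersion $t_j\colon U\hookrightarrow Y$ given by translation by the section $C_j$, and $t_j(C)=C_j$. By the projection formula there is an isomorphism, functorial in $N'$,
$$
\Phi_{N'}(\OO_{C_j}\boxtimes A')\simeq(t_j\times\id_S)_*\,\mathrm{pr}_{13*}(N'\otimes\mathrm{pr}_2^*A'),
$$
where the projections are those of $U\times S\times S$. This object is supported on $C_j\times S$, which proves the first assertion. For $i=j$, adjunction gives an isomorphism
$$
\Hom^*(\OO_{C_j}\boxtimes A,\Phi_{N'}(\OO_{C_j}\boxtimes A'))\simeq\Hom^*(\OO_C\boxtimes K,N'),\qquad K:=A'^\vee\boxtimes A,
$$
again functorial in $N'$. The map in the lemma thus becomes the composition
$$
\Hom^*(A,A')=\Hom^*(K,\OO_\Delta)\rightarrow\Hom^*(K,P)\rightarrow\Hom^*(\OO_C\boxtimes K,N).
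$$
The first arrow is the map $\Hom^*(A,A')\rightarrow\Hom^*(A,P(A'))$, which is bijective since $A'\in\mc P$. The second is bijective by \ref{L:N}.
\end{proof}

\subsection{Proof of \ref{P:key}}
Put $M=R\times R\times S\times\PP^1$ and
$$
G_i(A)=\OO_{D_i}\boxtimes\OO_{D_i}\boxtimes A\boxtimes\OO_{\PP^1}(i).
$$
The objects $\OO_{D_i}$ and $\OO_{\PP^1}(i)$ are exceptional, so $G_i$ is fully faithful. Let $\gamma$ be pushforward along translation by $s$ on both copies of $R$, followed by tensoring with $\OO_{\PP^1}(1)$ on the last factor. Then $\gamma G_i\simeq G_{i+1}$.

Write $\kappa$ also for the inclusion $Y\times S\hookrightarrow R\times R\times S$. The unit of adjunction and $e$ define a morphism of endofunctors of $D(R\times R\times S)$
$$
e'\colon\id\rightarrow\kappa_*\kappa^*\rightarrow\kappa_*\Phi_N\kappa^*.
$$
Let $\Omega=(-)\otimes\omega_{\PP^1}[1]$ be the Serre functor of $\PP^1$. The first infinitesimal neighborhood of the diagonal defines the Atiyah class $\mathrm{at}\colon\id\rightarrow\Omega$. Its value on $\OO(1)$ is a generator $c$ of $H^1(\PP^1,\omega_{\PP^1})$, and its value on $\OO(i)$ is $ic$. Multiplication by $c$ defines a second morphism $c\colon\id\rightarrow\Omega$. Taking external products of kernels, set
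$$
\Psi=(\kappa_*\Phi_N\kappa^*)\boxtimes\Omega,\qquad u=e'\boxtimes c,\qquad v=e'\boxtimes\mathrm{at}.
$$
Statement (3) holds by construction. By \eqref{E:restrict}, adjunction, and the K\"unneth formula, $\Hom^*(G_iA,\Psi G_jA')$ is identified with
$$
\Hom^*(\OO_{C_i}\boxtimes A,\Phi_N(\OO_{C_j}\boxtimes A'))\otimes\Hom^*(\OO(i),\Omega(\OO(j))).
$$
For $i=j$ the second factor is one-dimensional and spanned by $c$. Statements (1) and (2) now follow from \ref{L:delta}. \qed

\section{Proof of Theorem \ref{T:chain}}

Fix data as in \ref{P:key}. We apply \ref{T:orlov} twice: first to make the categories $G_i(\mc P)$ mutually orthogonal, and then to link them into a chain.

\begin{prop}\label{P:orth} There exist a smooth projective variety $V$ and Fourier--Mukai functors $F_i\colon D(S)\rightarrow D(V)$ ($i\in\ZZ$) and $\rho\colon D(V)\rightarrow D(M)$ such that $\rho F_i\simeq G_i$, each $F_i|_{\mc P}$ is fully faithful, and $\Hom(F_i\mc P,F_j\mc P)=0$ for $i\neq j$.
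\end{prop}
\begin{proof}
Define $\Theta$ by a distinguished triangle of kernels
\begin{equation}\label{E:theta}
\Theta\xrightarrow{\ r\ }\id\oplus\id\xrightarrow{(v,-u)}\Psi\rightarrow\Theta[1],
\end{equation}
and let $V,\alpha_1,\alpha_2$ be as in \ref{T:orlov}. By \ref{P:key} (3), the morphism $(1,i)\colon G_i\rightarrow G_i\oplus G_i$ has zero composition with $(v,-u)$. It therefore lifts to a morphism
$$
\eta_i\colon G_i\rightarrow\Theta G_i\simeq\alpha_1^R\alpha_2G_i .
$$
Let $F_i$ be the cone of the adjoint of $\eta_i$, so that we have a distinguished triangle
\begin{equation}\label{E:Fi}
\alpha_1G_i\rightarrow\alpha_2G_i\rightarrow F_i\rightarrow\alpha_1G_i[1].
\end{equation}
Put $\rho=\alpha_2^R$. Since $\rho\alpha_1=0$ and $\rho\alpha_2\simeq\id$, we have $\rho F_i\simeq G_i$.

Fix $A,A'\in\mc P$ and $i,j\in\ZZ$, and set
\begin{align*}
H&=\Hom^*(G_iA,G_jA')=\Hom^*(\alpha_2G_iA,F_jA'),\\
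H'&=\Hom^*(G_iA,\Theta G_jA')=\Hom^*(\alpha_1G_iA,\alpha_2G_jA').
\end{align*}
Define $\lambda,\lambda'\colon H\rightarrow H'$ by $\lambda(x)=\eta_j\circ x$ and $\lambda'(x)=\Theta(x)\circ\eta_i$. Their compositions with the map $r\colon H'\rightarrow H\oplus H$ are
\begin{equation}\label{E:lambda}
r\lambda(x)=(x,jx),\qquad r\lambda'(x)=(x,ix).
\end{equation}
In particular $\lambda$ is injective. Applying $\Hom^*(\alpha_1G_iA,-)$ to the triangle \eqref{E:Fi} for $F_jA'$, we find that $\Hom^*(\alpha_1G_iA,F_jA')=H'/\lambda(H)$. Applying $\Hom^*(-,F_jA')$ to the triangle for $F_iA$ then gives a long exact sequence
\begin{equation}\label{E:les}
\cdots\rightarrow\Hom^*(F_iA,F_jA')\xrightarrow{\ \rho\ }H\xrightarrow{\ \lambda'\ }H'/\lambda(H)\rightarrow\cdots .
\end{equation}

Suppose $i\neq j$. By \ref{P:key} (1) and \eqref{E:theta} the map $r\colon H'\rightarrow H\oplus H$ is bijective. By \eqref{E:lambda}, the map $(x,y)\mapsto y-jx$ identifies $H'/\lambda(H)$ with $H$, and the map $\lambda'$ in \eqref{E:les} with multiplication by $i-j$. Hence $\Hom^*(F_iA,F_jA')=0$.

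Suppose $i=j$. By \ref{P:key} (2) and (3), the map
$$
(v,-u)\colon H\oplus H\rightarrow\Hom^*(G_iA,\Psi G_iA')\simeq H
$$
is $(x,y)\mapsto ix-y$. It is surjective, so $r$ identifies $H'$ with its kernel, which is the image of $r\lambda$. Thus $H'/\lambda(H)=0$ and the map $\rho$ in \eqref{E:les} is bijective. Since $\rho F_i\simeq G_i$ is fully faithful, so is $F_i|_{\mc P}$.
\end{proof}

\subsection{Construction of the chain}
Apply \ref{T:orlov} to $V$ and the functor
$$
\Theta'=\rho^R\circ\Psi\circ(\id\oplus\gamma)\circ\rho .
$$
We obtain a smooth projective variety $Z$ and fully faithful functors $\beta_1,\beta_2\colon D(V)\rightarrow D(Z)$ with $\beta_2^R\beta_1=0$ and $\beta_1^R\beta_2\simeq\Theta'$. Define functors $I_n\colon\mc P\rightarrow D(Z)$ by
$$
I_{2i}=\beta_1F_i|_{\mc P},\qquad I_{2i+1}=\beta_2F_i|_{\mc P},
$$
and let $\mc A_n$ be the essential image of $I_n$. Each $I_n$ is fully faithful and has both adjoints, so $\mc A_n$ is a phantom.

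By \ref{P:orth} we have $\Hom(\mc A_m,\mc A_n)=0$ when $m\neq n$ have the same parity. The same vanishing holds for $m$ odd and $n$ even, because $\beta_2^R\beta_1=0$. In the remaining case
$$
\Hom^*(I_{2i}A,I_{2j+1}A')\simeq\Hom^*(G_iA,\Psi G_jA')\oplus\Hom^*(G_iA,\Psi G_{j+1}A').
$$
By \ref{P:key} this vanishes unless $i\in\{j,j+1\}$, that is, unless $|2i-(2j+1)|=1$. When $i\in\{j,j+1\}$ it is isomorphic to $\Hom^*(A,A')$, functorially in $A$ and $A'$. Yoneda's lemma then gives $\pi_{\mc A_{2i}}I_{2j+1}\simeq I_{2i}$, so $\pi_{\mc A_{2i}}$ restricts to an equivalence $\mc A_{2j+1}\rightarrow\mc A_{2i}$. This proves \ref{T:chain}. \qed

\section{Proof of Theorem \ref{T:braid}}

\begin{pg} Let $Z$ and the $\mc A_n$ be as in \ref{T:chain}, let $p\colon X\rightarrow Z$ be as in \ref{P:twist}, and put $T_n=T_{\mc A_n}$. By \ref{T:factor} and \ref{L:relations} there is a homomorphism
$$
B_\infty\rightarrow\Aut D(X),\qquad b\mapsto T_b,
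$$
sending $\sigma_n$ to $T_n$. Since $K_0(\mc A_n)=0$, the triangle \eqref{E:twist} shows that each $T_b$ acts trivially on $K_0(X)$.

The same triangle shows that $T_nE$ and $E$ have isomorphic restrictions to $X\setminus Z$ for every $E\in D(X)$. Hence so do $T_bE$ and $E$ for every $b\in B_\infty$. Call a morphism in $D(X)$ \emph{good} if its cone is supported on $Z$. Good morphisms are stable under composition and under the functors $T_b$, and the morphisms $E\rightarrow T_nE$ are good.
\end{pg}

\subsection{Injectivity}
We use the following theorem of Dehornoy \cite{Dehornoy}. If $b\in B_\infty$ is nontrivial then, after possibly replacing $b$ by $b^{-1}$, there exist $m\leq n$ such that $b$ is represented by a word in the letters
\begin{equation}\label{E:letters}
\sigma_m,\ \sigma_{m+1}^{\pm1},\ \dots,\ \sigma_n^{\pm1}
\end{equation}
in which $\sigma_m$ occurs. This is a known way of proving faithfulness of braid group actions; see for example \cite{Shpilrain}. Given such a $b$, we construct an object $E$ with $T_bE\not\simeq E$.

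Let $\mc C\subset D(Z)$ be the subcategory generated by $\mc A_{m+1},\dots,\mc A_n$. Listing the even indices first makes this sequence semiorthogonal, so $\mc C$ is admissible. Choose a nonzero object $A_0\in\mc A_m$. It does not lie in $\mc C$, because $\Hom(\mc C,\mc A_m)=0$ if $m$ is even and $\Hom(\mc A_m,\mc C)=0$ if $m$ is odd. Let $A$ be the cone of $\pi_{\mc C}A_0\rightarrow A_0$. Then $\Hom(\mc C,A)=0$ and $\Hom(A_0,A)=\Hom(A,A)\neq0$. Therefore
\begin{equation}\label{E:A}
\pi_{\mc A_m}A\neq0,\qquad \pi_{\mc A_k}A=0\quad(m<k\leq n).
\end{equation}
Put $E=p^*(A\otimes\omega_Z^{-1})[1]$, so that $z^!E\simeq A$. By \eqref{E:twist} and \eqref{E:A} we have $T_k^{\pm1}E\simeq E$ for $m<k\leq n$.

We note two properties of $E$. First, every good endomorphism of $E$ is an isomorphism. Indeed $p^*$ is fully faithful, so the endomorphism is of the form $p^*g$, and restriction to the section at infinity shows that $g$ is an isomorphism.

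Second, for every word $b'$ in the letters \eqref{E:letters} there is a good morphism $E\rightarrow T_{b'}E$. We have seen this for a single letter $\ell$. For a word $\ell b'$ we compose $E\rightarrow T_\ell E$ with the image under $T_\ell$ of a good morphism $E\rightarrow T_{b'}E$.

Now write $b=b''\sigma_mb'$, where $b''$ is a word in $\sigma_{m+1}^{\pm1},\dots,\sigma_n^{\pm1}$ and $b'$ is a word in the letters \eqref{E:letters}. Suppose that $T_bE\simeq E$. Then $T_mT_{b'}E\simeq T_{b''}^{-1}E\simeq E$, and we obtain a good endomorphism
$$
E\rightarrow T_mE\rightarrow T_mT_{b'}E\simeq E .
$$
It is an isomorphism, so $E\rightarrow T_mE$ is a split monomorphism. By \eqref{E:twist} the counit $z_*\pi_{\mc A_m}A\rightarrow E$ is then zero. This counit is adjoint to the identity of $\pi_{\mc A_m}A$, so $\pi_{\mc A_m}A=0$, contradicting \eqref{E:A}.

\subsection{Intersection with the identity component}
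Suppose that $T_b\simeq L\otimes g_*(-)$ with $L\in\Pic^0(X)$ and $g\in\Aut^0(X)$. Applying $T_b$ to skyscraper sheaves shows that $g$ fixes every point of $X\setminus Z$, so $g=\id$. The line bundle $L=T_b\OO_X$ is trivial on $X\setminus Z$, so $L\simeq\OO_X(dZ)$ for some $d$. The integer $d$ is the degree of $L$ on a fiber of $p$, which is zero. Thus $T_b\simeq\id$, and \ref{T:braid} is proved. \qed

\section{Proof of Theorem \ref{T:tits}}

By \ref{T:braid}, each of the three groups in \ref{T:tits} contains a copy of $B_\infty$. The theorem therefore follows from the next lemma, which uses only standard properties of braids.

\begin{lem} (1) The group $B_\infty$ has a subgroup which is locally solvable but not virtually solvable.

(2) The group $B_\infty$ is not linear over any field and is not residually finite.
\end{lem}
\begin{proof}
For $k\geq1$ let $c_k\in B_{2^k}$ be the braid in which the first $2^{k-1}$ strands cross in parallel over the next $2^{k-1}$. Conjugation by $c_k$ exchanges the two factors of the subgroup $B_{2^{k-1}}\times B_{2^{k-1}}\subset B_{2^k}$. Let $H_k$ be the group generated by $c_1,\dots,c_k$, with $H_0$ trivial. Then $H_{k-1}\times H_{k-1}$ is a normal subgroup of $H_k$ with cyclic quotient. By induction each $H_k$ is solvable, so $H_\infty=\bigcup_kH_k$ is locally solvable.

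The image of $H_k$ in the symmetric group on $2^k$ letters is the $k$-fold iterated wreath product of $\ZZ/2$. This is a Sylow $2$-subgroup, so it contains a copy of every group of order $2^k$. Finite $2$-groups have unbounded derived length, and hence $H_\infty$ is not solvable. Every finite quotient of a locally solvable group is solvable, so $H_\infty$ is not virtually solvable either. This proves (1).

A locally solvable linear group is solvable by a theorem of Zassenhaus \cite[Chapter 3]{Wehrfritz}, so $B_\infty$ is not linear. Finally, let $\varphi$ be a homomorphism from $B_\infty$ to a finite group. There exist $m$ and $n\geq m+3$ with $\varphi(\sigma_m)=\varphi(\sigma_n)$. Then $\varphi(\sigma_m)$ commutes with $\varphi(\sigma_{m+1})$, and the braid relation gives $\varphi(\sigma_m\sigma_{m+1}^{-1})=1$. Since $\sigma_m\sigma_{m+1}^{-1}$ is conjugate to $\sigma_1\sigma_2^{-1}$, the nontrivial element $\sigma_1\sigma_2^{-1}$ lies in the kernel of every such $\varphi$.
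\end{proof}

\end{document}
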